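\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title{Finite-time blow-up for an $L^2$ critical Boltzmann equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the two-dimensional Boltzmann equation with constant collision kernel is not globally well-posed in its scaling-critical space $L^2$. Every sufficiently large moving Maxwellian has smooth perturbations, arbitrarily small in $L^2\cap L^\infty$ and with finite moments up to any prescribed order, for which the $L^2$ and $L^\infty$ norms of the solution diverge in finite time. Until that time the solution is unique among mass-conserving renormalized solutions. There are also global solutions which do not scatter. The data are not Schwartz.
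\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns non-negative solutions $f(t,x,v)$, with $x,v\in\R^2$, of
\begin{equation}\label{BE}
(\partial_t+v\cdot\nabla_x)f=Q^+(f,f)-f\rho_f,\qquad \rho_f=\int_{\R^2}f\,dv .
\end{equation}
This is the Boltzmann equation with constant collision kernel. Its \emph{gain term} is the symmetric bilinear operator
\[
Q^+(g,h)(v)=\frac1{2\pi}\int_{\R^2\times\mathbb S^1}g(v')h(v_*')\,dv_*\,d\sigma,
\]
where $v'$ and $v_*'$ are $\frac12(v+v_*)\pm\frac12|v-v_*|\sigma$.

Global renormalized solutions exist by the theorem of DiPerna and Lions \cite{DL}. Chen, Denlinger and Pavlovi\'c have studied \eqref{BE} as a dispersive equation. They proved local well-posedness when $\langle v\rangle^s\langle\nabla_x\rangle^sf_0\in L^2$ with $s>\frac12$ \cite{CDP1}, and global well-posedness for regular data which are small in $L^2$ \cite{CDP2}. In \cite{CDP3} they treated large data. Every $f_0\ge0$ in $L^2$ with finite mass and second moments has a \emph{$(*)$-solution}, which is in particular a mass-conserving renormalized solution, continuous into $L^2$ on a maximal interval $[0,T^*)$. They characterized breakdown ($T^*<\infty$) and scattering. They also proved scattering for data close to a moving Maxwellian of any size, where closeness refers to the $L^2$ norm and to six moments.

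That theory leaves open whether breakdown ever occurs, and whether a global solution can fail to scatter. We show that both happen.

\subsection{Scale invariance.}
If $f$ solves \eqref{BE}, then for all $\lambda,\mu>0$ so does
\begin{equation}\label{scale}
(\lambda\mu)^{-1}f(\mu t/\lambda,\;x/\lambda,\;v/\mu).
\end{equation}
The $L^2$ norm is unchanged, while the mass is multiplied by $\lambda\mu$. Thus mass and entropy do not exclude a cascade in which a cloud of fixed $L^2$ norm repeatedly produces a smaller copy of itself. Such a cascade must raise the value of $f$ at every step. Free transport cannot do this, so it has to be done by collisions.

\subsection{Summary of results.}
We construct this cascade, by combining three mechanisms.

\emph{Cooling.} A Maxwellian whose tail has been removed relaxes to a colder one. The colder Maxwellian is tall enough to lie above a rescaled copy of the truncated one.

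\emph{Absorption.} A very fast beam has a small $L^2$ norm. It acts on slow particles as a pure absorber, because the products of collisions are fast. The absorption rate does not depend on the velocity of the slow particle. Nevertheless, beams arranged in a Besicovitch-type pattern can remove any prescribed part of phase space, up to a small error. They can therefore cut out the rescaled copy.

\emph{Feedback.} The beams of each step are adjusted to correct the errors of the previous step. All beams must be present in the initial data, so the adjustment is a fixed point problem.

\subsection{Comparison with earlier work.}
Blow-up has long been known when the loss term is deleted \cite{IS}. Singularities modelled on Euler implosions were recently constructed for the Landau equation \cite{BCG} and for the cutoff Boltzmann equation \cite{JS}, in three dimensions and for kernels $|v-v_*|^\gamma$ with $\sqrt3<\gamma\le2$. In those examples the spatial density diverges but $f$ stays bounded, and the implosions used there cannot serve for softer kernels \cite{GHS}. Here the kernel is constant and $f$ itself becomes unbounded. We know of no published example of this for the classical cutoff equation.

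Several ingredients come from elsewhere. Chen and Holmer \cite{CH} used focusing beams as absorbers to prove norm deflation. Cooling by evaporation is standard in atomic physics \cite{LRW}. Sets with prescribed projections go back to Davies \cite{Da} and Falconer \cite{Fa}; the version we need is proved here by a digit construction in the manner of \cite{Ke}. Blow-up by self-replication was proposed for fluids by Tao \cite{Ta}. We also use the projective symmetry of \cite{BI}, compactness and weak-strong uniqueness arguments of Lions \cite{Li}, and a double Duhamel estimate as in \cite{Gu}.

\section{Organization of this paper}

Section \ref{sec:not} fixes notation and Section \ref{sec:main} states the main theorem. Section \ref{sec:coll} contains basic estimates. Cooling is treated in Section \ref{sec:cycle} and absorption in Section \ref{sec:abs}. These are combined into one step of the cascade in Section \ref{sec:step}. The beams are estimated in Section \ref{sec:beams}, and the two parts of the theorem are proved in Sections \ref{sec:I} and \ref{sec:II}.

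\section{Notation}\label{sec:not}

The point $z=(X,v)\in\R^4$ labels the line $t\mapsto X+tv$. For functions $\varphi,\psi$ of $z$, put $\mathcal T(t)\varphi(x,v)=\varphi(x-tv,v)$ and
\begin{gather*}
\rho_t[\varphi](x)=\int\varphi(x-tv,v)\,dv,\qquad \nu_t[\varphi](z)=\rho_t[\varphi](X+tv),\\
Q_t^+(\varphi,\psi)(z)=Q^+(\mathcal T(t)\varphi,\mathcal T(t)\psi)(X+tv,v).
\end{gather*}
In these \emph{line variables}, which we use from Section \ref{sec:coll} on, \eqref{BE} reads
\begin{equation}\label{BL}
\partial_tf=Q_t^+(f,f)-\nu_t[f]f .
\end{equation}
A \emph{solution} is a non-negative function such that, on almost every line, both terms on the right are integrable in time and \eqref{BL} holds in integrated form. Renormalized solutions are solutions in this sense \cite{DL}. Pointwise statements are understood almost everywhere. In the construction $t\in[-1,0]$, and blow-up occurs at $t=0$.

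Parameters $\lambda\in(0,1)$ and $\gamma\in(\frac12,1)$ will be chosen in Section \ref{sec:cycle}. Set
\[
\mu=\lambda^\gamma,\qquad q=\frac\mu\lambda>1,\qquad \theta=2+\frac{1-\gamma}{2\gamma},\qquad \kappa=\gamma(\theta-2)=\frac{1-\gamma}2,
\]
\[
t_*=-1/q,\qquad I=[-1,t_*],\qquad I_n=q^{-n}I,\qquad S\varphi(X,v)=\frac1{\lambda\mu}\varphi\Big(\frac X\lambda,\frac v\mu\Big).
\]
If $f(t)$ is a solution on $I$, then $S^nf(q^nt)$ is a solution on $I_n$. We use a weight and two norms:
\[
\Psi=(1+|X|^\gamma+|v|)^{-\theta},\qquad \|\varphi\|=\|\varphi/\Psi\|_{L^\infty},\qquad \cN(\varphi)=\int_{-1}^0\big\|\rho_t[|\varphi|]\big\|_{L^\infty_x}dt .
\]
For a set $D$ we write $\cN(D)=\cN(\mathbf 1_D)$. The norm $\cN$ is translation invariant. For functions supported in a fixed compact set, $\|\varphi\|_{L^1}\lesssim\cN(\varphi)\lesssim\|\varphi\|_{L^\infty}$. Since $\mu^{2-\theta}=q^{1/2}$,
\begin{equation}\label{S}
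S^{-1}\Psi\le q^{-1/2}\Psi,\qquad \cN(S^{-1}\varphi)\le\cN(\varphi),\qquad \|S^{-1}\varphi\|_{L^1}=(\lambda\mu)^{-1}\|\varphi\|_{L^1}.
\end{equation}

\section{Main result}\label{sec:main}

\subsection{Preliminary remarks.}
The datum $m_0^{a,b,c}=a\exp(-b|v|^2-c|x|^2)$ generates a \emph{moving Maxwellian}, which solves both \eqref{BE} and the free transport equation. Its $L^2$ norm is $\frac\pi2a/\sqrt{bc}$. A global solution \emph{scatters} if $\mathcal T(-t)f(t)$ converges in $L^2$ as $t\to\infty$.

\subsection{Results.}

\begin{theorem*}[Main Theorem, Part One]
Let $\ell\ge2$ be an integer and let $0\le s<\frac12$. There is $N_0=N_0(\ell,s)$ such that, whenever $a/\sqrt{bc}\ge N_0$, there is $T<\infty$ with the following property. For every $\eps_0>0$ there is a non-negative $h\in C^\infty(\R^4)$ with
\begin{gather*}
\|h\|_{L^2}+\|h\|_{L^\infty}<\eps_0,\qquad \langle v\rangle^\ell\langle\nabla_x\rangle^sh\in L^2,\\
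(1+|x|+|v|)^\ell h\in L^1,\qquad (1+|x|+|v|)^{2-1/\ell}h\in L^\infty,
\end{gather*}
and there is a solution $f$ of \eqref{BE} on $[0,T)$ with datum $f_0=m_0^{a,b,c}+h$, such that:
\begin{enumerate}
\item $f\in C([0,T),L^p)$ for $1\le p<\infty$, $f$ is bounded on compact subintervals of $[0,T)$, and $\rho_f\lesssim(T-t)^{-1}$.
\item Every renormalized solution with datum $f_0$, whose mass does not exceed that of $f_0$, equals $f$ on $[0,T)$.
\item As $t\uparrow T$,
\[
\|f(t)\|_{L^2}^2\gtrsim\log\frac1{T-t},\qquad \|f(t)\|_{L^\infty}\gtrsim(T-t)^{-\ell}.
\]
\end{enumerate}
In particular, every $(*)$-solution with datum $f_0$ has $T^*=T<\infty$.
\end{theorem*}

\begin{theorem*}[Main Theorem, Part Two]
For every $\ell\ge2$ there is a smooth bounded $f_0\ge0$ with $(1+|x|+|v|)^\ell f_0\in L^1$ whose solution $f$ is global, is bounded on bounded time intervals, is unique in the sense of (2), and satisfies $\|f(t)\|_{L^2}^2\gtrsim\log t$ as $t\to\infty$. In particular $T^*=\infty$ and $f$ does not scatter.
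\end{theorem*}

\begin{remark}
Part One shows that the smallness of the moments cannot be dropped from the main theorem of \cite{CDP3}, even if the perturbation is also small in $L^\infty$.
\end{remark}

\begin{remark}
We do not obtain blow-up from Schwartz data, and that question remains open. The derivatives of $h$ are not bounded. The proof needs the free evolution of $h$ to have a density which is unbounded near time $T$, and this is impossible if $h\lesssim\langle v\rangle^{-\theta}$ with $\theta>2$. On the other hand, the free evolution conserves all $L^p$ norms, so (3) is entirely due to collisions.
\end{remark}

\section{Estimates for the collision operator}\label{sec:coll}

For a unit vector $\omega$, identified with an angle, let $R_\omega g(v)=\int_\R g(v+r\omega)\,dr$.

\begin{lemma}
For $g,h\ge0$ on $\R^2$,
\begin{equation}\label{carl}
Q^+(g,h)(v)=\frac1\pi\int_0^\pi R_\omega g\,R_{\omega^\perp}h\,d\omega=\frac1\pi\int\frac{g(u)}{|v-u|}R_{(v-u)^\perp/|v-u|}h(v)\,du,
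\end{equation}
\begin{equation}\label{CS}
\int_0^\pi(R_\omega g)^2d\omega\le4\|g\|_\infty\rho_g,\qquad Q^+(g,h)\le\frac4\pi\big(\|g\|_\infty\rho_g\|h\|_\infty\rho_h\big)^{1/2}.
\end{equation}
For any $\theta>2$ and $\tau>0$, the function $\psi_\tau=(\tau+|v|)^{-\theta}$ satisfies
\begin{equation}\label{psi}
\rho_{\psi_\tau}\lesssim\tau^{2-\theta},\qquad Q^+(\psi_\tau,\psi_\tau)\lesssim\tau^{2-\theta}\psi_\tau,\qquad \int_0^\pi(R_\omega\psi_\tau)^2d\omega\lesssim\frac{\tau^{3-2\theta}}{\tau+|v|}.
\end{equation}
\end{lemma}

\begin{proof}
Write $v'=v+r\omega$ and $v_*'=v+r'\omega^\perp$. Then $dv_*d\sigma=2\,dr\,dr'\,d\omega$, which gives Carleman's formula \eqref{carl}. Rearrangement on a line gives $(R_\omega g)^2\le4\|g\|_\infty\int|r|g(v+r\omega)dr$, and \eqref{CS} follows. For \eqref{psi} use $R_\omega\psi_\tau\lesssim(\tau+|v\wedge\omega|)^{1-\theta}$, and note that one of $|v\wedge\omega|$ and $|v\cdot\omega|$ is at least $|v|/2$.
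\end{proof}

For $|t|\le1$ we have $\mathcal T(t)\Psi\approx\psi_\tau(v)$ with $\tau=1+|x|^\gamma$. Hence
\begin{equation}\label{alg}
Q_t^+(\Psi,\Psi)+\nu_t[\Psi]\Psi\lesssim\langle X+tv\rangle^{-\kappa}\Psi .
\end{equation}
By considering separately $|v|\ge|X|/2$ and $|v|<|X|/2$, we also have
\begin{equation}\label{line}
\int_{-1}^0(\tau+|X+tv|)^{-\alpha}dt\lesssim(\tau+|z|)^{-\alpha}\qquad(0<\alpha<1,\ \tau\ge0).
\end{equation}
By \eqref{alg} and the contraction principle, \eqref{BL} is locally well-posed in the norm $\|\cdot\|$, and solutions continue as long as this norm stays bounded. Non-negativity, continuity and finiteness of the mass are preserved.

\begin{lemma}\label{lem:L1}
Let $f$ be a solution on a compact time interval, with finite mass and bounded density.
\begin{enumerate}
\item If $\tilde f$ is another such solution, then $\|f-\tilde f\|_{L^1}$ is at most $C$ times its initial value, where $C$ depends only on the interval and the bounds for the densities.
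\item If $\tilde f$ is any solution with the same datum, whose mass does not exceed its initial value, then $\tilde f=f$.
\end{enumerate}
\end{lemma}

\begin{proof}
The difference $u=f-\tilde f$ satisfies
\begin{equation}\label{diff}
\partial_tu+\nu_t[f]u=Q_t^+(u,f+\tilde f)-\nu_t[u]\tilde f .
\end{equation}
Since $\int Q^+(g,h)dv=\rho_g\rho_h$, Gronwall's inequality gives (1).

For (2), note that $Q^+(f,f)-Q^+(\tilde f,\tilde f)\le2Q^+(f,u_+)$, by comparison with $\min(f,\tilde f)$. Where $u>0$ we also have $\nu_t[\tilde f]\tilde f-\nu_t[f]f\le\nu_t[u_-]f$. Thus $\partial_tu_+\le2Q_t^+(f,u_+)+\nu_t[u_-]f$. As $f$ conserves mass, $\|u_-\|_{L^1}\le\|u_+\|_{L^1}$. Gronwall's inequality gives $u_+=0$, and then $u_-=0$.
\end{proof}

\begin{lemma}\label{lem:cpt}
As $f$ ranges over the solutions on $I$ with $\|f(t)\|\le A$, the functions $\nu_t[f]$ and $Q_t^+(f,f)$ range over a relatively compact subset of $L^1_{\rm loc}(I\times\R^4)$.
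\end{lemma}

\begin{proof}
The function $\mathcal T(t)f$ and its image under $\partial_t+v\cdot\nabla_x$ are $O(\langle v\rangle^{-\theta})$. By the averaging lemma \cite{GLPS}, its velocity averages against any fixed compactly supported $L^2$ function are relatively compact in $L^2_{\rm loc}(dt\,dx)$. This proves the claim for $\nu_t[f]$.

The map $g\mapsto R_\omega g(v)$ is compact from $L^2(|v|\le M)$ to $L^2(|v|\le M;\,dv\,d\omega)$, because the square of the latter norm is at most $C_M\iint g(u)g(u')|u-u'|^{-1}$. So it is a norm limit of maps of finite rank. Velocities beyond $M$ contribute $O(M^{1-\theta})$. Hence $R_\omega\mathcal T(t)f$ is relatively compact in $L^2_{\rm loc}(dt\,dx\,dv\,d\omega)$, and \eqref{carl} concludes the proof.
\end{proof}

\section{The cooling cycle}\label{sec:cycle}

\subsection{The projective symmetry.}
For a function $f(t,X,v)$ of the line variables, with $t<0$, define
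\begin{equation}\label{proj}
\tilde f(s,y,w)=f(-1/s,\;w,\;sw-y),\qquad s>0 .
\end{equation}
Then $f$ solves \eqref{BL} if and only if $\tilde f$ solves \eqref{BE} in the variables $(s,y,w)$. Indeed, lines correspond to lines, with $x=y/s$. At a fixed point $(s,y)$, the map $w\mapsto v=sw-y$ is a similarity of ratio $s$. It multiplies both collision terms by $s^2$, while $dt=s^{-2}ds$.

\subsection{Construction of the cycle.}

\begin{proposition}\label{prop:cycle}
There are $\gamma<1$ arbitrarily close to $1$, $\lambda\in(0,1)$, $c_0>0$, a non-zero function $0\le G\in C_c^\infty(\R^4)$, and a continuous solution $g$ on $I$ with $g(-1)=G$ and $\sup_I\|g(t)\|<\infty$, with the following property. Let $G_1=SG$ and $\cE_g=\exp(-\int_I\nu_t[g]dt)$. At all points within distance $2$ of $\supp G_1$,
\begin{equation}\label{cycle}
\cE_g\le\lambda\mu/100,\qquad g(t_*)-G\cE_g\ge G_1+c_0 .
\end{equation}
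\end{proposition}

\begin{proof}
\emph{Step 1: the parameters.} Let $p_0(w)=\zeta(w)e^{-|w|^2}$. Here $0\le\zeta\le1$ is smooth and radial, equals $1$ for $|w|\le R$, and vanishes for $|w|\ge R+1$. Define $\alpha$ and $\lambda$ by
\[
\varrho:=\int p_0=\pi\alpha,\qquad \int|w|^2p_0=\pi\alpha\lambda^2 .
\]
The Maxwellian with this mass and energy is $M=\alpha\lambda^{-2}e^{-|w|^2/\lambda^2}$. Put $q=\alpha^{-2}$ and $\mu=q\lambda$.

For large $R$ we have $\frac12\le\alpha<1$ and $1-\alpha\lambda^2\ge R^2(1-\alpha)$. Hence $\log\lambda^{-2}\ge(R^2/2-1)\log\alpha^{-1}$, and
\[
1-\gamma=\frac{\log q}{\log(1/\lambda)}\le\frac8{R^2-2}.
\]
Moreover,
\begin{equation}\label{below}
(\lambda\mu)^{-1}p_0(w/\lambda)\le\alpha M(w).
\end{equation}

\emph{Step 2: homogeneous relaxation.} The spatially homogeneous solution with datum $p_0$ is the Wild sum
\[
p(\sigma)=\varrho\sum_{n\ge1}e^{-\varrho\sigma}(1-e^{-\varrho\sigma})^{n-1}p^{(n)},\qquad p^{(n)}=\frac1{n-1}\sum_{j=1}^{n-1}Q^+(p^{(j)},p^{(n-j)}),
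\]
with $p^{(1)}=p_0/\varrho$. By induction, $p^{(n)}$ is supported in $|w|^2\le n(R+1)^2$, and \eqref{CS} gives $\|p^{(n)}\|_\infty\le n\|p^{(1)}\|_\infty$. So $p$ and $\partial_\sigma p$ decay faster than any power of $w$, locally uniformly in $\sigma$.

It is classical that $p(\sigma)\to M$ in $L^1$; we recall a proof. The radial Fourier transform satisfies
\[
\partial_\sigma\hat p(r)+\varrho\hat p(r)=\frac1\pi\int_0^\pi\hat p(r|\cos\omega|)\,\hat p(r\sin\omega)\,d\omega .
\]
The mean of $\cos^4+\sin^4$ is $\frac34$, so $\sup_rr^{-4}|\hat p-\hat M|\lesssim e^{-\varrho\sigma/4}$, as in \cite{GTW}. By the $H$-theorem, $p(\sigma)$ is uniformly integrable and tight. The compactness of $R_\omega$ then gives convergence of the Radon transforms in $L^1$. By \eqref{carl}, $Q^+(p,p)\to\varrho M$ in $L^1$, and Duhamel's formula gives $p\to M$ in $L^1$.

Next, \eqref{CS} gives
\[
Q^+(p,p)\ge\varrho M-2Q^+(M,(M-p)_+)\ge\varrho M-C\|p-M\|_{L^1}^{1/2}.
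\]
By Duhamel's formula we can therefore fix $\Lambda$ so large that, with $\sigma=\Lambda(q-1)$,
\begin{equation}\label{relax}
e^{-\varrho\sigma}\le\frac{\lambda\mu}{200},\qquad p(\sigma)-e^{-\varrho\sigma}p_0\ge\frac{1+\alpha}2M\quad\text{for }|w|\le R+3 .
\end{equation}

\emph{Step 3: localization.} Let $0\le\chi\le1$ be smooth and even, supported in the unit disc, and equal to $1$ on the disc of radius $\mu^{1/2}$. Put $G=\Lambda\chi(v/N)p_0(X)$ with $N$ large. Under \eqref{proj}, the interval $I$ becomes $[1,q]$, and the datum becomes $\Lambda\chi((y-w)/N)p_0(w)$. The function
\[
g_N(s,y,w)=\Lambda\chi(y/N)\,p\big(\Lambda\chi(y/N)(s-1),w\big)
\]
satisfies this initial condition and \eqref{BE} up to errors $O(N^{-1}\langle w\rangle^{-3})$. By \eqref{psi}, the collision operator is bounded in the norm $\sup\langle w\rangle^3|\cdot|$. So for large $N$ the exact solution $\tilde g$ exists on $[1,q]$, and
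\[
|\tilde g-g_N|\lesssim N^{-1}\langle w\rangle^{-3}.
\]

A line within distance $2$ of $\supp G_1$ has $|w|\le R+3$ and $|y|\le\mu N+2+q(R+3)$. For large $N$ we thus have $\chi(y/N)=1$ along it. Also $G_1\le\alpha\Lambda M(X)$ by \eqref{below}. Hence \eqref{cycle} follows from \eqref{relax} when $N$ is large.

It remains to prove decay in $v=sw-y$. Let $k(s)=\sup\langle y-sw\rangle^3\tilde g$. By \eqref{psi} and \eqref{CS},
\[
\langle w\rangle^3Q^+(\tilde g,\tilde g)\lesssim1,\qquad \langle y\rangle^3Q^+(\tilde g,\tilde g)\lesssim\langle y\rangle^3\sup_w\tilde g\lesssim k(s)+1 .
\]
Gronwall's inequality, applied first with truncated weights, shows that $k$ is bounded. Thus $g\lesssim\langle z\rangle^{-3}\lesssim\Psi$.
\end{proof}

From now on we fix such a cycle. Since $q=\lambda^{-(1-\gamma)}$, we can take $\gamma$ so close to $1$ that
\begin{equation}\label{gamma}
\lambda^{1/4}q^{5\ell}<1,\qquad \lambda q^{\ell(\ell+1)}<1,\qquad \lambda^{1/2-s}q^{\ell^2}<1,\qquad (\lambda\mu)^{-1}\ge q^\ell .
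\end{equation}

\section{Absorbers with prescribed shadows}\label{sec:abs}

In this section $d\in\{1,2\}$, and $\cN$ is defined in dimension $d$ by the same formula as before. An absorption rate $\mathsf a(t,x)\ge0$ gives the line $z$ the optical depth
\[
\cX\mathsf a(z)=\int\mathsf a(t,X+tv)\,dt .
\]

\subsection{Velocity filters.}

\begin{lemma}\label{lem:filter}
Let $\mathsf A\subset\R^d$ be a closed ball, let $\mathsf C$ be a compact set disjoint from it, and let $\eps>0$. There are non-negative $\mathsf a^\pm\in C_c^\infty(\R\times\T^d)$ such that
\[
\cX\mathsf a^+\ge1\ \text{ on }\T^d\times\mathsf A,\qquad \int_{\T^d\times\mathsf A}|\cX\mathsf a^--1|^2\le\eps,
\]
and such that the compact sets $\mathsf S^\pm=\{(x-tv,v):(t,x)\in\supp\mathsf a^\pm,\ v\in\mathsf C\}$ have measure at most $\eps$.
\end{lemma}

\begin{proof}
After a Galilean shear, $\mathsf A=\{|v|\le r'\}$ and $\mathsf C\subset\{|v|\ge r\}$ with $r>r'$. Let $\xi(\sigma)=r^{-1}(\cos2\pi\sigma,\sin2\pi\sigma)$ if $d=2$, and let $\xi$ be the first component of this if $d=1$. The linear map
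\[
L(\sigma,v)y=y-(\xi(\sigma)\cdot y)v
\]
has determinant $1-\xi(\sigma)\cdot v$. It is uniformly invertible for $v\in\mathsf A$. For each $v\in\mathsf C$, it is singular for some $\sigma\in[0,1]$.

Let $J$ be a large integer. Put $\xi_j=\xi(j/J)$, $L_j=L(j/J,v)$ and $c_j=2^{-j}e^{\pm C_1j/J}$. Let $e_1,\dots,e_J$ be uniform on $\{\pm1\}^d$ and let $U$ be uniform on $[-1,1]^d$, all independent. Consider the random point
\begin{equation}\label{point}
(t,x)=\sum_{j=1}^Jc_j(\xi_j\cdot e_j,\,e_j)+c_J(\xi_J\cdot U,\,U).
\end{equation}
Then $x-tv=Y_0$, where $Y_j=\sum_{i>j}c_iL_ie_i+c_JL_JU$. The constants below do not depend on $J$.

Let $v\in\mathsf A$ and $T_j=c_jL_j[-1,1]^d$. The $2^d$ translates $c_jL_je+T_j$, with $e\in\{\pm1\}^d$, tile $2T_j$. Since $L_{j-1}^{-1}L_j=\mathrm{Id}+O(1/J)$, we can fix $C_1$ so that $2T_j\supset T_{j-1}$ for the sign $+$, and $2T_j\subset T_{j-1}$ for the sign $-$. Now $Y_J$ is uniform on $T_J$ and $Y_{j-1}=c_jL_je_j+Y_j$. By downward induction, the density of $Y_j$ is at least (sign $+$) or at most (sign $-$)
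\[
2^{-d(J-j)}|T_J|^{-1}\mathbf 1_{T_j}.
\]
For $j=0$ the constant here is comparable to $1$, and $T_0$ lies between two fixed balls about the origin.

Let $v\in\mathsf C$. Choose $\sigma$ with $L_*=L(\sigma,v)$ singular, and $j$ with $|j/J-\sigma|\le1/J$. Then $|L_i-L_*|\lesssim(i-j+1)/J$ for $i\ge j$. So $Y_j$ has size $O(2^{-j})$ and lies within $O(2^{-j}/J)$ of the range of $L_*$. As $Y_0-Y_j$ takes at most $2^{dj}$ values, the $O(2^{-J}/J)$-neighborhood of the support of $Y_0$ has measure $O(1/J)$.

Mollify the law of \eqref{point} at scale $2^{-J}/J$ and periodize it in $x$. The resulting function $\mathsf a$ has a shadow of measure $O(1/J)$ for each $v\in\mathsf C$. For the sign $+$, let $\mathsf a^+$ be a constant times a sum of boundedly many translates of $\mathsf a$. For the sign $-$, the function $\cX\mathsf a(\cdot,v)$ is bounded and has mean $1$ when $v\in\mathsf A$. Let $\mathsf a^-$ be the average of $n$ independent uniform translates of $\mathsf a$ in $x$. The expected value of $\int_{\T^d\times\mathsf A}|\cX\mathsf a^--1|^2$ is $O(1/n)$, and $|\mathsf S^-|=O(n/J)$. Choose $n$, and then $J$.
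\end{proof}

\subsection{General shadows.}

\begin{lemma}\label{lem:sundial}
Let $W$ be a bounded open interval and let $\eps>0$. In each of the following cases there are $0\le\mathsf a\in C_c^\infty(W\times\R^d)$ and a set $D$ with $\cN(D)\le\eps$, as described.
\begin{enumerate}
\item Given a continuous $\psi\ge0$ on a compact set $\mathsf K\subset\R^{2d}$, we have $|\cX\mathsf a-\psi|\le\eps$ on $\mathsf K\setminus D$.
\item Given disjoint compact sets $\mathsf K_0,\mathsf K_1$, we have $\cX\mathsf a\ge1$ on all of $\mathsf K_1$, and $\cX\mathsf a=0$ on $\mathsf K_0\setminus D$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $t_0\in W$ and use the coordinates $(y,v)$, with $y=X+t_0v$. For $0\le\chi\in C_c^\infty(\R^d)$ and a large integer $k$, let $\mathsf a_k=k\chi(x)\mathsf a^\pm(k(t-t_0),kx)$. Uniformly for bounded $v$,
\begin{equation}\label{ak}
\cX\mathsf a_k=\int\chi(y+\sigma v/k)\,\mathsf a^\pm(\sigma,ky+\sigma v)\,d\sigma=\chi(y)\,\cX\mathsf a^\pm(ky,v)+O(1/k).
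\end{equation}
Also, for every compact $\mathsf S\subset\T^d\times\R^d$,
\begin{equation}\label{equi}
\limsup_{k\to\infty}\cN(\{z:(ky,v)\in\mathsf S\})\le|\mathsf S|.
\end{equation}
To see this, let $\Phi\ge\mathbf 1_{\mathsf S}$ be continuous with compact support. For $t\ne t_0$, the Riemann--Lebesgue lemma gives $\int\Phi(k(x+(t_0-t)v),v)\,dv\to\iint\Phi$ uniformly in $x$. Now integrate in $t$. Below, $\mathsf V$ is a closed ball containing all the velocities in question.

(1) Extend $\psi$ to a non-negative continuous function with compact support. Choose finitely many small disjoint closed balls $\mathsf A_i$ which cover $\mathsf V$ up to measure $\eps$. Choose $0\le\chi_i\in C_c^\infty$ with $|\chi_i(y)-\psi(y,v)|\le\eps$ for $v\in\mathsf A_i$. Take open balls $\mathsf A_i'\supset\mathsf A_i$ with $\sum|\mathsf A_i'\setminus\mathsf A_i|\le\eps$. Let $\mathsf a$ be the sum of the functions $\mathsf a_k$ built from $\chi_i$ and the filters $\mathsf a_i^-$ for the pairs $(\mathsf A_i,\mathsf V\setminus\mathsf A_i')$.

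Put into $D$ the lines whose velocity lies in no $\mathsf A_i$ or in some $\mathsf A_i'\setminus\mathsf A_i$. Add those for which $(ky,v)$ lies in some $\mathsf S_i^-$ or in some set $\{|\cX\mathsf a_i^--1|\ge\eps\}\cap(\T^d\times\mathsf A_i)$. If the filters are accurate enough and $k$ is large, then \eqref{equi} gives $\cN(D)\lesssim\eps$. By \eqref{ak}, $|\cX\mathsf a-\psi|\lesssim\eps$ off $D$. Since $\eps$ is arbitrary, (1) follows.

(2) Cover $\mathsf K_1$ by finitely many products $\{\chi_i\ge2\}\times\mathsf A_i$. Take them so small that, for some open balls $\mathsf A_i'\supset\mathsf A_i$, a neighborhood of $\supp\chi_i\times\overline{\mathsf A_i'}$ misses $\mathsf K_0$. Form the same sum with the filters $\mathsf a_i^+$. For large $k$, \eqref{ak} gives $\cX\mathsf a\ge1$ on $\mathsf K_1$. On $\mathsf K_0$, the $i$th integral in \eqref{ak} vanishes unless $(ky,v)\in\mathsf S_i^+$. Apply \eqref{equi}.
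\end{proof}

\subsection{Absorbers made of beams.}
An infinitely fast beam occupies a whole line in the plane at one instant. For a profile $0\le\beta\in C_c^\infty(W\times\R\times\mathbb S^1)$ we therefore define
\[
\cD\beta(z)=\iint\beta\big(t,(X+tv)\wedge\omega,\omega\big)\,d\omega\,dt .
\]

\begin{proposition}\label{prop:mask}
Lemma \ref{lem:sundial} holds for $d=2$ with $\cD\beta$ in place of $\cX\mathsf a$, provided that in (2) the condition $\cX\mathsf a=0$ is replaced by $\cD\beta\le\eps$.
\end{proposition}

\begin{proof}
Let $\Omega$ be a closed disc containing $X+tv$ for $t\in W$ and all $z$ in question. Regard $x=(x_1,x_2)\in\Omega$ as a pair $(X,v)$ in dimension one. Then $\cX\hat{\mathsf a}(x)=\int\hat{\mathsf a}(\eta,x_1+\eta x_2)\,d\eta$, and $x_1+\eta x_2=\langle\eta\rangle\,x\wedge\omega$ for $\omega=(-\eta,1)/\langle\eta\rangle$. Thus $\cX\hat{\mathsf a}(x)=\int\hat\beta(x\wedge\omega,\omega)\,d\omega$ for some $0\le\hat\beta\in C_c^\infty$.

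Given finitely many such $\hat{\mathsf a}_i$ and times $t_i\in W$, multiply $\hat\beta_i$ by a narrow bump of integral $1$ at $t_i$, and sum. This gives a profile $\beta$ for which $\cD\beta$ is uniformly as close as we please to $\sum_i\cX\hat{\mathsf a}_i(X+t_iv)$. Moreover, if $\Omega'\subset\Omega$, then the lines in question with $X+t_iv\in\Omega'$ form a set whose $\cN$ norm is at most
\[
\int_{-1}^0\min\big(C,|\Omega'|(t-t_i)^{-2}\big)\,dt .
\]
This tends to $0$ with $|\Omega'|$.

Let $\mathsf a$ be given by Lemma \ref{lem:sundial} with $d=2$. In case (1), approximate $\cX\mathsf a$ uniformly by a Riemann sum $\sum_i\mathsf a_i(X+t_iv)$. Then apply Lemma \ref{lem:sundial}(1) with $d=1$ to each $\mathsf a_i$ on $\Omega$, with sufficiently high accuracy.

In case (2), by compactness there are finitely many times $t_i$ and a $c>0$ such that every line of $\mathsf K_1$ passes at some time $t_i$ through $\{x\in\Omega:\mathsf a(t_i,x)\ge c\}$. At each $t_i$, every line of $\mathsf K_0\setminus D$ lies in $\{x\in\Omega:\mathsf a(t_i,x)=0\}$. Apply Lemma \ref{lem:sundial}(2) with $d=1$ to these pairs of sets, and multiply the result by $2$.
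\end{proof}

\section{One step of the cascade}\label{sec:step}

\subsection{Constants.}
Let $O$ and $O^+$ be the sets of points within distance $1$ and $2$ of $\supp G_1$. Let $B=\{(X,v):(\lambda X,\mu v)\in O\}$, so that $\supp G\subset B$.

Choose $R_0$ such that $|X+tv|^2+|v|^2\le R_0^2$ on $O^+$ for all $t\in[-1,0]$, and put
\[
N_0=eR_0^2(\|G_1\|_\infty+c_0).
\]
The scaling \eqref{scale} preserves $a/\sqrt{bc}$. So we may assume in Part One that $b=c=R_0^{-2}$ and $a\ge N_0/R_0^2$. Placed at time $t$, the datum $m_0^{a,b,c}$ becomes
\[
\mathfrak m_t(z)=a\exp\big(-(|X+tv|^2+|v|^2)/R_0^2\big),
\]
and $\mathfrak m_t\ge G_1+c_0$ on $O^+$. Let
\[
K=2\big(\sup_I\|g\|_{L^\infty}+a+2\big),\qquad A=\sup_I\|g\|+\|K\mathbf 1_B\|+\sup_{-1\le t\le0}\|\mathfrak m_t\|+2 .
\]
Finally, fix a compact set $Z\subset\{G>0,\ X\wedge v\ne0\}$ of positive measure on which $\mu\max|v|<\min|v|$. The remaining parameters are chosen in the order $\delta,\eta,r,\eps,L$.

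\subsection{Stability of the cycle.}

\begin{lemma}\label{lem:clean}
There are $\delta>0$ and $0<\eta\le\frac12\int_ZG$ with the following property. Let $0\le\varphi\le K\mathbf 1_B$, and suppose that $u_0=\varphi-G$ satisfies $\cN(u_0)\le\delta$ and $\|u_0\|_{L^1}\le\eta$. Then the solution $F^0$ with $F^0(-1)=\varphi$ exists on $I$, and $F^0\le A\Psi$. Moreover $F^0(t_*)=u_0\cE+\mathcal R$, where
\begin{gather*}
0\le\cE\le\lambda\mu/50,\qquad F^0(t_*)\ge G_1+\tfrac34c_0,\qquad \mathcal R\le\|g(t_*)\|_{L^\infty}+1\qquad\text{on }O^+,\\
\cN(\mathcal R-g(t_*))\le\delta/8 .
\end{gather*}
The functions $\mathcal R$ form a relatively compact subset of $L^1(O^+)$.
\end{lemma}

\begin{proof}
Suppose that $F^0\le A\Psi$ on $[-1,t']$. Let $u=F^0-g$ and $\cE(t)=\exp(-\int_{-1}^t\nu_\sigma[F^0]d\sigma)$. By \eqref{diff}, for $t\le t'$,
\[
|u(t)-u_0\cE(t)|\le\Gamma:=\int_{-1}^{t'}\big(Q_\sigma^+(|u|,F^0+g)+\nu_\sigma[|u|]g\big)d\sigma .
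\]
By \eqref{alg}, \eqref{line} and \eqref{CS},
\begin{equation}\label{Gam}
\Gamma\lesssim\langle z\rangle^{-\kappa}\Psi,\qquad \Gamma\lesssim\Big(\int_{-1}^{t'}\nu_\sigma[|u|]\,d\sigma\Big)^{1/2}.
\end{equation}
Lemma \ref{lem:L1} gives $\|u(\sigma)\|_{L^1}\lesssim\eta$. We estimate $\rho_t[\Gamma]$ using the first bound in \eqref{Gam} for $|v|>M$, and the second for $|v|\le M$. For all $t\in[-1,0]$,
\begin{align*}
\rho_t[\Gamma](x)&\lesssim M^{2-\theta}+M\Big(\int_{-1}^{t'}\int_{|v|\le M}\rho_\sigma[|u(\sigma)|]\big(x-(t-\sigma)v\big)\,dv\,d\sigma\Big)^{1/2}\\
&\lesssim M^{2-\theta}+M\Big(\int_{-1}^0\min\big(M^2,\eta(t-\sigma)^{-2}\big)d\sigma\Big)^{1/2}.
\end{align*}
Given $\delta$, choose $M$ and then $\eta$ so that $\rho_t[\Gamma]\le\delta/8$. Since $|u|\le|u_0|+\Gamma$, we obtain
\[
\int_{-1}^{t'}\nu_\sigma[|u|]\,d\sigma\le2\delta,\qquad \Gamma\lesssim\min(\langle z\rangle^{-\kappa}\Psi,\ \delta^{1/2}).
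\]
For small $\delta$ this gives $\Gamma\le\Psi$, and so $F^0\le g+\varphi+\Gamma\le(A-1)\Psi$. By continuity we may take $t'=t_*$.

Let $\cE=\cE(t_*)$ and $\mathcal R=F^0(t_*)-u_0\cE$. Then $|\cE-\cE_g|\le2\delta$, $|\mathcal R-g(t_*)|\le\Gamma$, and $F^0(t_*)\ge g(t_*)-G\cE-\Gamma$. For small $\delta$ the stated bounds follow from \eqref{cycle}. Compactness follows from Lemma \ref{lem:cpt} and the formula
\[
\mathcal R=G\cE+\int_I\frac{\cE}{\cE(t)}\,Q_t^+(F^0,F^0)\,dt .\qedhere
\]
\end{proof}

\subsection{Two classes of states.}
Let $P$ be convolution with a smooth probability density supported in $|z|\le r\le1$. Fix $r$ so small that $|G_1-PG_1|\le c_0/4$ and
\begin{equation}\label{r}
\cN\big(\mathbf 1_O(1-P)\varphi\big)\le\delta/8,\qquad \|(1-P)\psi\|_{L^1(O)}\le\lambda\mu\eta/4 .
\end{equation}
Here $\varphi$ is $g(t_*)$ or any $\mathfrak m_t$, and $\psi$ is any $\mathcal R$ from Lemma \ref{lem:clean} or any $\mathfrak m_t$. This is possible by continuity and compactness.

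Next, $\eps>0$ will be small. Implicit constants in the rest of this section depend only on quantities fixed so far. Given $\eps$, let $L$ be so large that $B\cup O^+\subset\{|z|\le L\}$, that $L^{-\kappa}\le\eps^2$, and that $\mathfrak m_t\le\eps\Psi$ for $|z|>L$. Put
\[
t_1=t_*-\eps^2,\qquad W=(t_1,t_*).
\]
Absorption will take place during $W$.

Let $\cK$ be the set of $\varphi\ge0$ such that
\[
\varphi\le K\text{ on }B,\quad \varphi\le\eps\Psi\text{ off }B,\quad \cN(\varphi\mathbf 1_B-G)\le\delta,\quad \|\varphi\mathbf 1_B-G\|_{L^1}\le\eta .
\]
Let $\cK'$ be the set of $\varphi\ge0$ such that
\begin{gather*}
\varphi\le(A+1)\Psi,\qquad \varphi\le q^{1/4}\eps\Psi\ \text{ for }|z|>L,\qquad G_1+\tfrac12c_0\le\varphi\le K-1\ \text{ on }O^+,\\
\cN\big(\mathbf 1_O(\varphi-P\varphi)\big)\le\delta/2,\qquad \|\varphi-P\varphi\|_{L^1(O)}\le\lambda\mu\eta/2 .
\end{gather*}
Note that $\mathfrak m_{t_1}\in\cK'$.

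\subsection{Relaxation and absorption.}
We consider functions $F$ which satisfy, on a subinterval of $I$,
\begin{equation}\label{pert}
\begin{gathered}
\partial_tF=Q_t^+(F,F)-(\nu_t[F]+\mathsf a)F+\Sigma,\\
0\le F\le(A+3)\Psi,\qquad \mathsf a\ge0,\qquad \Sigma\ge0,\qquad \int\Sigma\,dt\le\eps^2\Psi .
\end{gathered}
\end{equation}
The next two lemmas hold when $\eps$ is small enough, and we fix such an $\eps$.

\begin{lemma}\label{lem:relax}
Let \eqref{pert} hold on $[-1,t']$, with $t'\le t_1$, $\mathsf a\le\eps$ and $F(-1)\in\cK$. Then $F\le(A+1)\Psi$. If $t'=t_1$, then $F(t_1)\in\cK'$.
\end{lemma}

\begin{proof}
Let $F^0$ be the solution of Lemma \ref{lem:clean} with $\varphi=F(-1)\mathbf 1_B$. The difference $e=F-F^0$ satisfies $\|e(-1)\|\le\eps$ and
\[
\partial_te+(\nu_t[F]+\mathsf a)e=Q_t^+(e,F+F^0)-(\nu_t[e]+\mathsf a)F^0+\Sigma .
\]
By \eqref{alg} and Gronwall's inequality, $\|e(t)\|\lesssim\eps$. This proves the first claim. If $t'=t_1$, it also gives
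\[
F(t_1)=u_0\cE+\mathcal R+O(\eps)\Psi .
\]
The bounds on $O^+$ follow from Lemma \ref{lem:clean}, since $|u_0|\le K$. For $|z|>L$, we drop the loss terms in \eqref{pert} and use \eqref{alg} and \eqref{line}:
\[
F(t_1)\le(\eps+CL^{-\kappa}+\eps^2)\Psi\le q^{1/4}\eps\Psi .
\]
On $O$, the operator $P$ involves only values on $O^+$, and it does not increase either norm. By Lemma \ref{lem:clean} and \eqref{r},
\begin{gather*}
\cN\big(\mathbf 1_O(1-P)F(t_1)\big)\le\tfrac\delta{25}+\tfrac\delta8+\tfrac\delta4+C\eps\le\tfrac\delta2,\\
\|(1-P)F(t_1)\|_{L^1(O)}\le\lambda\mu\eta\big(\tfrac1{25}+\tfrac14\big)+C\eps\le\tfrac12\lambda\mu\eta .\qedhere
\end{gather*}
\end{proof}

\begin{lemma}\label{lem:absorb}
There are profiles $\beta_0,\dots,\beta_J$ supported in $W$, and a map $\Theta$ from $\cK'$ to the simplex $\Delta=\{\vartheta\in[0,1]^J:\sum\vartheta_i=1\}$, continuous for the $L^1(O^+)$ norm, with the following property. Write $\beta(\vartheta)=\beta_0+\sum_{i\ge1}\vartheta_i\beta_i$. Let \eqref{pert} hold on $[t_1,t']$, with $t'\le t_*$ and $F(t_1)\in\cK'$. Then $F\le(A+2)\Psi$. If $t'=t_*$ and
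\begin{equation}\label{depth}
\Big|\int_W\mathsf a\,dt-\cD\beta\big(\Theta(F(t_1))\big)\Big|\le\eps\qquad\text{for }|z|\le L,
\end{equation}
then $S^{-1}F(t_*)\in\cK$.
\end{lemma}

\begin{proof}
For $\varphi\in\cK'$ we have $P\varphi\ge G_1+c_0/4$ on $O$. On $O$ define
\[
m_\varphi=\max(G_1/P\varphi,\ \eps)\in[\eps,1],\qquad \psi_\varphi=-\log m_\varphi .
\]
The functions $\psi_\varphi$ are uniformly bounded and uniformly Lipschitz, and they depend continuously on $\varphi$. Let $\psi_1,\dots,\psi_J$ be an $\eps$-net for them in $C(O)$, consisting of non-negative functions. Let $\Theta_i(\varphi)$ be proportional to $(2\eps-\|\psi_\varphi-\psi_i\|_{C(O)})_+$. Then $|\sum\Theta_i(\varphi)\psi_i-\psi_\varphi|\le2\eps$.

By Proposition \ref{prop:mask} there are profiles $\beta_i$ and a set $D$ with $\cN(D)\le\eps$ such that
\begin{gather*}
|\cD\beta_i-\psi_i|\le\eps\ \text{ on }O\setminus D\quad(1\le i\le J),\\
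\cD\beta_0\le\eps\ \text{ on }\supp G_1\setminus D,\qquad \cD\beta_0\ge2\log(1/\eps)\ \text{ on }\{|z|\le L\}\setminus O .
\end{gather*}

Let $\varphi=F(t_1)$. Since $|W|=\eps^2$, \eqref{alg} and \eqref{pert} give
\[
F(t)=\varphi\exp\Big(-\int_{t_1}^t\mathsf a\Big)+O(\eps^2)\Psi .
\]
This proves the first claim. Now assume \eqref{depth}. Considering $|z|>L$ and $|z|\le L$ in turn, we get $F(t_*)\le q^{1/2}\eps\Psi$ off $O$. On $O$ we get $F(t_*)\le K$.

Put $m=\exp(-\int_W\mathsf a\,dt)$. On $\supp G_1\setminus D$ we have $|\int_W\mathsf a\,dt-\psi_\varphi|\le5\eps$. On the rest of $O\setminus D$ we have $m_\varphi=\eps$ and $m\le2\eps$. Hence $|m-m_\varphi|\lesssim\eps+\mathbf 1_D$ on $O$. There we write
\[
F(t_*)-G_1=(m-m_\varphi)\varphi+m_\varphi(\varphi-P\varphi)+(m_\varphi P\varphi-G_1)+O(\eps^2).
\]
The third term lies between $0$ and $K\eps$. So $\mathbf 1_O(F(t_*)-G_1)$ has $\cN$ norm at most $\delta/2+C\eps\le\delta$, and $L^1$ norm at most $\lambda\mu\eta/2+C\eps\le\lambda\mu\eta$. Now apply \eqref{S}.
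\end{proof}

\section{Fast beams}\label{sec:beams}

From now on constants may depend on the profiles $\beta_i$, but not on the integers $k,n,n_0,n_1$. Let $V_k=q^{\ell k}$. Fix $0\le\phi\in C_c^\infty((1,2))$ with $\int\phi(r)r\,dr=1$. With $\omega=v/|v|$, define
\[
H_k[\beta](z)=\frac{q^k}{V_k^2}\,\phi\Big(\frac{|v|}{V_k}\Big)\,\beta\Big(-q^k\frac{X\cdot v}{|v|^2},\ \frac{X\wedge\omega}{\lambda^k},\ \omega\Big).
\]
Here $-X\cdot v/|v|^2$ is the time of closest approach to the origin, and $X\wedge\omega$ is the impact parameter. With $U_k=V_k/\mu^k$,
\begin{equation}\label{limit}
\rho_t\big[S^{-k}H_k[\beta]\big](x)=\iint\phi(r)\,\beta\Big(t-\frac{x\cdot\omega}{rU_k},\,x\wedge\omega,\,\omega\Big)r\,dr\,d\omega .
\end{equation}
As $k\to\infty$, this converges to $\int\beta(t,x\wedge\omega,\omega)\,d\omega$, uniformly for bounded $x$.

Let $\bar H_k=H_k[\beta_0+\dots+\beta_J]$, which dominates every $H_k[\beta(\vartheta)]$. It is $O(q^kV_k^{-2})$ and is supported where
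\begin{equation}\label{supp}
V_k\le|v|\le2V_k,\qquad |X\cdot\omega|\lesssim V_kq^{-k},\qquad |X\wedge\omega|\lesssim\lambda^k .
\end{equation}
At a point $x$ only the directions with $|x\wedge\omega|\lesssim\lambda^k$ contribute. Hence, for $t\in[-1,0]$,
\begin{equation}\label{dens}
\rho_t[\bar H_k](x)\lesssim q^k\frac{\lambda^k}{\lambda^k+|x|}\mathbf 1_{|x|\lesssim V_k}.
\end{equation}
The profiles have compact support in $W$. So if $t\notin q^{-k}W$, then $|x|\gtrsim V_kq^{-k}\ge1$ on the support of $\rho_t[\bar H_k]$, and
\begin{equation}\label{off}
\rho_t[\bar H_k]\lesssim q^k\lambda^k=\mu^k .
\end{equation}
The next lemma says that the products of collisions with a beam are negligible.

\begin{lemma}\label{lem:fast}
For all $k,n\ge0$,
\[
\int_{I_n}Q_t^+(\bar H_k,S^n\Psi)\,dt\lesssim\lambda^{k/4}V_k^3\,S^n\Psi .
\]
\end{lemma}

\begin{proof}
We have $S^n\Psi=q^{n/2}d(z)^{-\theta}$, where $d(z)=\mu^n+|X|^\gamma+|v|$. Let $t\in I_n$ and $x=X+tv$. Since
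\[
|tv|^\gamma\le\mu^n(|v|/\mu^n)^\gamma\le\mu^n+|v|,
\]
we have $d(z)\approx\tau+|v|$ with $\tau=\mu^n+|x|^\gamma$. It therefore suffices to estimate the time integral of
\[
\mathsf r=Q^+(\mathcal T(t)\bar H_k,\psi_\tau)(x,v)/\psi_\tau(v).
\]
Only points $x$ in the support of $\rho_t[\bar H_k]$ matter. There $y:=\lambda^k+|x|\lesssim V_k$. Also $\tau\approx y^\gamma$, because either $k=n$ or $|x|\gtrsim1$.

Suppose that $|v|\ge8V_k$. For $|u|\le2V_k$, the line through $v$ perpendicular to $v-u$ is at distance at least $|v|/2$ from the origin. Since $\tau\lesssim|v|$, the second formula in \eqref{carl} gives
\[
\mathsf r\lesssim\rho_t[\bar H_k]\lesssim q^k\lambda^{k/4}y^{-1/4}.
\]
By \eqref{line}, the time integral is $O(q^k\lambda^{k/4})$.

Suppose that $|v|\le8V_k$. Then $|z|\lesssim V_k$ on every line that matters. By \eqref{dens}, $\|\bar H_k\|_\infty\,\rho_t[\bar H_k]\lesssim\lambda^k/y\le1$. So the Cauchy--Schwarz inequality in \eqref{carl}, together with \eqref{CS} and \eqref{psi}, gives
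\[
\mathsf r\lesssim(\lambda^k/y)^{1/4}\,\tau^{3/2-\theta}\,d(z)^{\theta-1/2}\approx\lambda^{k/4}y^{-3/4}d(z)^{\theta-1/2}.
\]
Here we used $\gamma(\theta-\frac32)=\frac12$. Moreover $d(z)\lesssim V_k(\lambda^k+|z|)^\gamma$ and $\theta-\frac12\le2$. By \eqref{line},
\[
\int_{I_n}\mathsf r\,dt\lesssim\lambda^{k/4}V_k^2(\lambda^k+|z|)^{\gamma-1/4}\lesssim\lambda^{k/4}V_k^3 .\qedhere
\]
\end{proof}

\section{Proof of the main theorem: Part I}\label{sec:I}

\subsection{The system with feedback.}
Let $s_k=q^{-k}t_1$. Fix integers $n_0\le n_1$ and controls $\vartheta_k\in\Delta$ for $n_0\le k\le n_1$. On $[s_{n_0},q^{-n_1}t_*]$ we solve
\begin{equation}\label{sys}
\partial_tF=Q_t^+(f,f)-\nu_t[f]F,\qquad \partial_tE=-\nu_t[f]E,\qquad f=F+EH(t),
\end{equation}
with $F(s_{n_0})=S^{n_0}\mathfrak m_{t_1}$ and $E(s_{n_0})=1$. The beams are
\[
H(t)=\sum_{k=n_0}^{n_1}H_k[\beta(\vartheta_k(t))],\qquad
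\vartheta_k(t)=\begin{cases}\vartheta_k,&t<s_k,\\ \vartheta_k':=\Theta(S^{-k}F(s_k)),&t\ge s_k .\end{cases}
\]
Thus $EH$ consists of the beam particles which have not yet collided, and the $k$th beam is reset just before it acts. Between these resets, $f$ solves \eqref{BL}. Write $F_n(t)=S^{-n}F(q^{-n}t)$ for $t\in I$.

\begin{proposition}\label{prop:sys}
If $n_0$ is large, then for all $n_1$ and all controls the solution of \eqref{sys} exists on the whole interval. It satisfies
\[
0\le F_n\le(A+2)\Psi,\qquad F_n(t_1)\in\cK',\qquad F_n(-1)\in\cK\quad(n>n_0).
\]
\end{proposition}

\begin{proof}
There are finitely many beams, each bounded with compact support. So \eqref{sys} is locally well-posed in the norm $\|F\|+\|E\|_{L^\infty}$, with $F\ge0$ and $0\le E\le1$. We argue by induction on $n$ and by continuity in time. Assume that $F_j\le(A+3)\Psi$ for all $j$ up to the current time, which lies in $I_n$. The function $F_n$ solves the equation in \eqref{pert}, with $\mathsf a$ and $\Sigma$ obtained by rescaling
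\[
\nu_t[EH]\qquad\text{and}\qquad 2Q_t^+(EH,F)+Q_t^+(EH,EH).
\]
Below, $o(1)$ refers to $n_0\to\infty$, uniformly in $n$, $n_1$ and the controls.

\emph{The source.} By \eqref{supp}, $\bar H_j\lesssim V_j^2S^n\Psi$ for all $j$ and $n$. In each term $Q_t^+(\bar H_k,\bar H_j)$ we apply this to the smaller index. Lemma \ref{lem:fast} and \eqref{gamma} then give
\[
\int\Sigma\,dt\lesssim\sum_{k\ge n_0}\lambda^{k/4}V_k^5\,\Psi=o(1)\Psi .
\]

\emph{Absorption outside $W$.} By \eqref{off}, $\mathsf a\lesssim\sum_{k\ge n_0}\mu^k=o(1)$ for $t\le t_1$. During $W$, the same bound holds for the contribution of all beams other than the $n$th.

\emph{Absorption during $W$.} Let $z\in\supp\bar H_n$, so that $|v|\ge1$. In the variables of step $j$ this line has speed at least $\mu^{-j}$. By \eqref{alg}, \eqref{line} and \eqref{dens}, up to the current time,
\[
\int\nu_t[f](z)\,dt\lesssim\sum_{j\ge n_0}\mu^{\kappa j}+\sum_{k\ge n_0}q^k\lambda^{k/4}=o(1).
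\]
So $E=1-o(1)$ on the support of the $n$th beam. By \eqref{limit}, $\int_W\mathsf a\,dt=\cD\beta(\vartheta_n')+o(1)$ for $|z|\le L$.

For large $n_0$, the hypotheses of Lemmas \ref{lem:relax} and \ref{lem:absorb} are therefore satisfied. These lemmas improve the assumed bound to $(A+2)\Psi$. They also give the implications
\[
F_n(t_1)\in\cK'\ \Longrightarrow\ F_{n+1}(-1)\in\cK\ \Longrightarrow\ F_{n+1}(t_1)\in\cK' .
\]
The induction starts from $F_{n_0}(t_1)=\mathfrak m_{t_1}\in\cK'$.
\end{proof}

\subsection{The convergence argument.}
The solution of \eqref{sys} depends continuously on the controls, and $\Theta$ is continuous. So $(\vartheta_k)\mapsto(\vartheta_k')$ is a continuous map of $\Delta^{n_1-n_0+1}$ into itself. By Brouwer's theorem it has a fixed point. At a fixed point no beam is changed by its reset, and $f=f^{(n_1)}$ is a true solution of \eqref{BL}.

Let $n_1\to\infty$ along a subsequence on which every control converges, say to $\vartheta_k$. By \eqref{supp}, $\|\bar H_k\|_{L^1}\lesssim\lambda^kV_k$, which is summable. So the data converge in $L^1$ to
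\begin{equation}\label{data}
S^{n_0}\mathfrak m_{t_1}+\sum_{k\ge n_0}H_k[\beta(\vartheta_k)].
\end{equation}
By Proposition \ref{prop:sys}, \eqref{dens} and \eqref{off}, the solutions satisfy on $I_n$, uniformly in $n_1$,
\begin{equation}\label{upper}
f\le(A+2)S^n\Psi+\sum_{k\ge n_0}\bar H_k,\qquad \rho_t[f]\lesssim q^n\approx|t|^{-1}.
\end{equation}
By Lemma \ref{lem:L1}(1), they converge in $C([s_{n_0},t],L^1)$ for every $t<0$. The densities are bounded, so the collision terms converge in $L^1$ too. The limit $f$ is a solution on $[s_{n_0},0)$ with datum \eqref{data}, and it satisfies \eqref{upper}. This proves (1), and Lemma \ref{lem:L1}(2) proves (2).

\subsection{Divergence of the norms.}
Let $Z_n=\{(\lambda^nX,\mu^nv):(X,v)\in Z\}$. These sets are disjoint by the choice of $Z$, and $|Z_n|=(\lambda\mu)^{2n}|Z|$. Since $F_n(-1)\in\cK$ and $\eta\le\frac12\int_ZG$, we have in the limit
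\[
\int_{Z_n}f(-q^{-n})\,dz\ge\frac{(\lambda\mu)^n}2\int_ZG\qquad(n>n_0).
\]
As $X\wedge v\ne0$ on $Z$, the lines of $Z_n$ stay at distance $\gtrsim\lambda^n$ from the origin. For $z\in Z_n$ and $j\ge n$, the bounds \eqref{upper}, \eqref{alg}, \eqref{dens} and \eqref{off} give
\[
\int_{I_j}\nu_t[f](z)\,dt\lesssim\lambda^{\kappa(j-n)}+\lambda^{j-n}+q^{-j}.
\]
The sum over $j\ge n$ is bounded independently of $n$. Dropping the gain term in \eqref{BL}, we obtain
\[
\int_{Z_n}f(t)\,dz\gtrsim(\lambda\mu)^n\qquad\text{for all }t\in[-q^{-n},0).
\]
Thus $\|f(t)\|_{L^2(Z_n)}\gtrsim1$ for these $t$. For $t\in I_n$ with $n>n_0$ we conclude, using \eqref{gamma}, that
\[
\|f(t)\|_{L^2}^2\gtrsim n-n_0,\qquad \|f(t)\|_{L^\infty}\gtrsim(\lambda\mu)^{-n}\gtrsim|t|^{-\ell}.
\]
This proves (3).

\subsection{The initial data.}
Replace $f(t)$ by $S^{-n_0}f(q^{-n_0}t)$, return to the variables $(x,v)$, and translate the initial time $t_1$ to $0$. The blow-up time becomes $T=|t_1|$, which does not depend on $n_0$. The datum becomes $m_0^{a,b,c}+h$, where
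\[
h=\mathcal T(t_1)S^{-n_0}\sum_{k\ge n_0}H_k,\qquad H_k=H_k[\beta(\vartheta_k)].
\]
Each point lies in boundedly many of the supports, and the sum is locally finite. So $h$ is smooth. By \eqref{supp}, $|z|\lesssim V_k$ on $\supp H_k$, and
\[
\|H_k\|_{L^\infty}\lesssim V_k^{-2+1/\ell},\qquad \|H_k\|_{L^1}\lesssim\lambda^kV_k,\qquad \|H_k\|_{L^2}+\lambda^k\|\nabla_XH_k\|_{L^2}\lesssim\lambda^{k/2}.
\]
The first bound gives the pointwise decay of $h$. The $\ell$th moment of $H_k$ is $O(\lambda^kV_k^{\ell+1})$. By interpolation, $\|\langle v\rangle^\ell\langle\nabla_X\rangle^sH_k\|_{L^2}\lesssim V_k^\ell\lambda^{k(1/2-s)}$. Both are summable by \eqref{gamma}. Finally,
\[
\|h\|_{L^2}\lesssim\lambda^{n_0/2},\qquad \|h\|_{L^\infty}\lesssim(\lambda\mu)^{n_0},
\]
and these are as small as we wish when $n_0$ is large.

A $(*)$-solution is renormalized and conserves mass, so it equals $f$ on $[0,T)$. By (1), (3) and the maximality of $T^*$, it has $T^*=T$. \qed

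\section{Proof of the main theorem: Part II}\label{sec:II}

Let $f$ be the solution on $[s_{n_0},0)$ constructed in Section \ref{sec:I}, and define $\tilde f$ by \eqref{proj}. Then $\tilde f$ solves \eqref{BE} on $[1/|s_{n_0}|,\infty)$. At each time, it is obtained from $f$ by a linear change of variables of determinant one. So its datum is smooth and bounded, with finite $\ell$th moments, and $\tilde f$ is bounded on bounded time intervals. By \eqref{upper},
\[
\rho_{\tilde f}(s,y)=s^{-2}\rho_{-1/s}[f(-1/s)](y/s)\lesssim s^{-1},
\]
so Lemma \ref{lem:L1}(2) gives uniqueness. Finally,
\[
\|\tilde f(s)\|_{L^2}^2=\|f(-1/s)\|_{L^2}^2\gtrsim\log s
\]
for large $s$. A solution which scatters is bounded in $L^2$, so $\tilde f$ does not scatter. A translation in time completes the proof. \qed

\end{document}
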